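# The moduli space of regular surfaces with $K^2=8$ and $p_g=4$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal M$ be the moduli space of minimal complex surfaces of general type with $K^2=8$, $p_g=4$, $q=0$. The following is known.

* Bauer and Pignatelli [BP] classified the surfaces whose canonical map factors through an involution. They form six irreducible families $\mathcal M_0^{\rm div},\mathcal M_0,\mathcal M_2^{(0)},\mathcal M_2^{(1)},\mathcal M_4^{(2)},\mathcal M_4^{\rm DV}$, of dimensions $29,28,32,33,34,38$. The last two give irreducible components $\mathcal G$ and $\mathcal V$. The component $\mathcal G$ contains all surfaces with a genus 2 pencil, and its members are simply connected. The members of $\mathcal V$ have torsion $\mathbb Z/2$ (see also [CFM], [Su]).
* Ciliberto [Ci] described a 34-dimensional family whose canonical maps are birational onto octics.
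* Starnone, and Mendes Lopes and Pardini [MP], studied canonical maps of degree 3, assuming that the general canonical curve is smooth.
* Catanese, Liu and Pignatelli [CLP], extending [Ol], proved that the even surfaces (those with $K$ divisible by 2) form one connected component. It is the union of two 35-dimensional irreducible components $\mathcal E_1,\mathcal E_2$, and its members are simply connected.
* Murakami [Mu] placed $\mathcal M_0$ in the boundary of a 32-dimensional stratum.

Thus $\mathcal M$ was known to have at least five irreducible components and at least three connected components. Its full description is raised as an open problem in [CLP]. We drop the hypothesis of a canonical involution and determine all the components.

**Theorem A.** *$\mathcal M$ has exactly seven irreducible components.*

| Component | Dimension | Canonical map of the general member |
|---|---|---|
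| $\mathcal C$ | 34 | birational morphism onto an octic |
| $\mathcal D$ | 34 | birational onto a sextic, two base points |
| $\mathcal G$ | 34 | degree 2, genus 2 pencil |
| $\mathcal T$ | 35 | degree 3, surface not even |
| $\mathcal E_1$ | 35 | morphism, surface even |
| $\mathcal E_2$ | 35 | has base points, surface even |
| $\mathcal V$ | 38 | degree 2, torsion $\mathbb Z/2$ |

**Theorem B.** *$\mathcal M$ has exactly three connected components:*
$$\mathcal C\cup\mathcal D\cup\mathcal G\cup\mathcal T,\qquad \mathcal E_1\cup\mathcal E_2,\qquad \mathcal V .$$
*Each of $\mathcal D,\mathcal G,\mathcal T$ meets $\mathcal C$. Two surfaces in $\mathcal M$ are deformation equivalent if and only if they are homotopy equivalent.*

**Theorem C.** *We have $\mathcal M_0,\mathcal M_2^{(0)}\subset\mathcal C$ and $\mathcal M_2^{(1)}\subset\mathcal D$. The general member of each of these three families lies on no other component.*

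The component $\mathcal D$ is new. The general surfaces of $\mathcal T$ are those of type $(M_2)$ in [MP], and we show that they form a further component. The completeness of the list and Theorems B and C are also new. We use the results of [BP] and [CLP] quoted above. Strata of dimension below 34 are bounded, not enumerated.

## 2. Preliminaries

By Kuranishi's theorem, every irreducible component of $\mathcal M$ has dimension at least $10\chi-2K^2=34$. We may therefore discard families with at most 33 moduli.

### 2.1. The cases

Let $\varphi:S\dashrightarrow\Sigma\subset\mathbb P^3$ be the canonical map. Its image is a surface [BP, §1]. The case $\deg\varphi=2$ is covered by [BP], so assume $\deg\varphi\ne2$. Then $d=\deg\varphi\cdot\deg\Sigma\ge5$.

Write $|K|=|M|+Z$, with $Z$ the fixed part. If $Z\neq0$, then $MZ$ is even and positive, and $8=M^2+MZ+KZ$. Hence $MZ=2$ and $M^2\in\{5,6\}$.

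In all cases $M^2-d\le3$, so the base points of $|M|$ are simple. Its general member is smooth, of genus 9 if $Z=0$ and of genus $M^2+2\geq 7$ otherwise. A plane quintic has genus at most 6, so $d\ge 6$. Four cases remain.

* **(a)** $|K|$ is free, and $\varphi$ is birational or has degree 4 onto a quadric.
* **(b)** $Z=0$, there is one base point, and $\varphi$ is birational onto a septic.
* **(c)** $Z=0$, there are two base points (possibly infinitely near), and $d=6$.
* **(d)** $Z\ne0$, $|M|$ is free of genus 8, and $d=6$.

In (c) and (d), $\varphi$ is birational or has degree 3 onto a quadric.

Let $\tilde S$ be the blow-up of the base points and $H$ the pullback of a plane. In (b) and (c) we have $K_{\tilde S}=H+2E$, where $E$ is the sum of the total exceptional divisors.

### 2.2. Adjoints

Suppose that $\varphi$ is birational. Let $I$ be the ideal of the conductor curve $\Gamma\subset\mathbb P^3$ of $\Sigma$. It is unmixed, and $\deg\Gamma=\binom{d-1}2-g(H)$. The holomorphic 2-forms correspond to $Q\cdot H^0(\mathcal O(1))$ for some $Q\in H^0(I(d-5))$. We use the following local fact.

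> **(2.1)** A plane curve germ whose conductor has two generators has multiplicity at most 2. Its equation lies in the square of the conductor ideal.

Indeed, the conductor is isomorphic as a module to the normalization, whose minimal number of generators is the multiplicity. The second statement is clear for $y^2=x^n$.

**Lemma 2.2.** *No $S\in\mathcal M$ is birational to a multiplicity-one component of a complete intersection surface $Y_{2,4}\subset\mathbb P^4$.*

*Proof.* We have $\omega_Y=\mathcal O(1)$. The 2-forms of $S$ give four independent linear forms vanishing on all other components and on the non-normal locus. They have only one common zero, so $Y$ is irreducible and normal.

On the minimal resolution $K=H-D$, where $D\neq0$ is exceptional. Only exceptional curves can be fixed in $|K|$, so $K$ is nef. Hence $K_S^2=8+D^2<8$. ∎

Consequently **$\varphi$ is not birational in case (d)**. Otherwise $\Gamma$ is a plane conic $\{Q=q=0\}$. By (2.1), $\Sigma$ has equation $a_2q^2+a_3qQ+a_4Q^2$. Setting $z=q/Q$ contradicts Lemma 2.2.

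### 2.3. Elliptic points of degree one

By this we mean normal Gorenstein singularities of geometric genus 1 whose canonical cycle on the minimal resolution has square $-1$. By Laufer and Reid ([La], [KM, Theorem 4.57]), such a point has equation
$$w^2+v^3+a(u)v+b(u),\qquad \operatorname{ord}a\ge4,\quad \operatorname{ord}b\ge6 .$$
Its blow-up with weights $1,2,3$ for $u,v,w$ has only rational double points.

An *elliptic ideal* $\mathfrak a$ at a smooth point $P$ of a threefold $V$ is the ideal of functions of weight $\ge6$ in coordinates of these weights. The quotient $\mathcal O/\mathfrak a$ has a basis of 16 monomials. All but $u^4,u^3v,u^5$ have ordinary degree at most 3.

Starting from any given coordinates, one can take
$$u=X_1,\qquad v=X_2,\qquad w=X_3+\alpha u^2,$$
with the $X_i$ linear in the given coordinates. The ideal depends only on $\alpha$ and the flag $\langle X_3\rangle\subset\langle X_2,X_3\rangle$. So the elliptic ideals at $P$ form an irreducible 4-dimensional family. We call the tangent line $X_2=X_3=0$ the *axis*.

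**Lemma 2.3.** *Let $V$ be a hypersurface in $\mathbb P^4$. Then $\mathfrak a$ imposes at least 13 conditions on cubics. It imposes 16 unless $\alpha=0$ and the axis has contact of order at least 4 with $V$.*

*Proof.* Use affine linear coordinates $X_1,\dots,X_4$, with $X_4=0$ the tangent hyperplane. The 13 basis monomials of degree at most 3 are represented by cubics. For $u^2w$ and $\alpha\ne0$, use $X_3w\equiv-\alpha u^2w$.

Suppose that some linear form $X$ equals $au^2$ modulo weight $\ge3$, with $a\neq0$. Then $u^2X$, $uvX$, $uX^2$ supply the three missing monomials.

Otherwise $\alpha=0$ and $X_4\equiv buv+cu^3$ modulo weight $\geq 4$. If $c\ne0$, use $uX_4$, $vX_4$, $u^2X_4$. If $c=0$, the axis has contact of order at least 4. ∎

## 3. Free canonical systems

In case (a) the canonical ring $R$ is Gorenstein, with $\omega_R=R(1)$ and Hilbert series $(1+t+4t^2+t^3+t^4)/(1-t)^3$. As in [Ci], we study it as a module over linear forms. We make no assumption on the singularities of $\Sigma$.

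**Proposition 3.1.** *At most one component of $\mathcal M$ has a general member with $|K|$ free and $\varphi$ birational. It has dimension 34.*

*Proof.* **Step 1: a basis.** The inclusion of $\omega_R$ in the canonical module of the octic sends the generator to a nonzero cubic. Choose general coordinates $x,x_1,x_2,x_3$, so that $x^8$ occurs in the octic and $x^3$ in this cubic.

Then $R$ is free over $B=\mathbb C[x_1,x_2,x_3]$. Duality gives a $B$-linear map $\lambda:R\to B$ of degree $-4$ such that $\lambda(rs)$ is a perfect pairing. On $B[x]$ it is the coefficient of $x^7$ after multiplying by the cubic and reducing modulo the octic. So we may assume $\lambda(x^4)=1$.

The submodule $U=\langle1,x,\dots,x^4\rangle$ is therefore unimodular. Its orthogonal complement has an orthonormal basis $y=(y_1,y_2,y_3)$ of degree 2. Orthogonality gives
$$xy=ay+c,\qquad f(x)=\sum c_iy_i .$$
Here $a$ is a symmetric matrix over $B_1$, $c\in B_3^3$, and $f\in B[x]$ is homogeneous and monic of degree 5. After shifting $x$, the matrix $a$ is traceless.

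Put $L_{ijk}=\lambda(y_iy_jy_k)\in B_2$ and $L_k=(L_{ijk})_{ij}$. We have $\lambda(x^ny_iy_j)=(a^n)_{ij}$ for $n\le5$. The pairing on $U$ is the residue pairing of $B[x]/(f)$. Its inverse Gram matrix is the coefficient matrix of the Bezoutian $\beta(s,t)=(f(s)-f(t))/(s-t)$. Thus $(a,c,f,L)$ determines $R$.

**Step 2: associativity.** The expression
$$\lambda(xy_iy_jy_k)=\sum_m a_{im}L_{mjk}+c_i\delta_{jk}\tag{3.1}$$
is symmetric in $i,j$. Setting $k=j$ and summing expresses $c$ bilinearly in $a$ and $L$. In particular $a\ne0$, since $R$ is a domain.

Write
$$f=\det(x-a)\,(x^2+k_1x+k_2)+r_3x^2+r_4x+r_5 .$$
Symmetry of $\lambda(y_iy_jy_ky_l)$ says that $\sum L_m\otimes L_m+\beta(a\otimes1,1\otimes a)$ vanishes on alternating tensors. Evaluating $\beta$ on pairs of eigenvalues of $a$, this becomes
$$\sum_m\operatorname{adj}L_m=r_3a-r_4 .\tag{3.2}$$
Also $f(a)=\sum c_mL_m$. So $r_3,r_4,r_5$ are determined by $(a,L)$. Hence $R$ is determined by $(a,L)$ and the 9 coefficients of $k_1,k_2$.

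For a fixed surface our choices have $12+1+3$ parameters. The graded automorphism group of $R$ has dimension 1. A family with $n$ moduli therefore gives an $(n+15)$-dimensional set of tuples $(a,L,k_1,k_2)$.

It suffices to show that the pairs $(a,L)$ lie in the union of an irreducible set of dimension 40 and sets of smaller dimension.

**Step 3: the count.** Let $\mathsf S$ be the 5-dimensional space of traceless symmetric matrices. The $SO_3$-equivariant map
$$\Lambda^2\mathsf S\to\operatorname{Sym}^3\mathbb C^3,\qquad b\wedge b'\mapsto\det(by,y,b'y)$$
has $y_1y_2y_3$ and $y_1^2y_3$ in its image. It therefore hits both irreducible summands of the target, and is an isomorphism.

By duality, $L$ is the same as an alternating form $\xi$ on $\mathsf S$ with values in $B_2$. Contracting (3.1) with $\epsilon_{ijp}b_{pk}$, for $b\in\mathsf S$, gives $\xi(a,\cdot)=0$. Write $a=\sum_{i\le\rho}x_ie_i$ for a basis $e_1,\dots,e_5$ of $\mathsf S$.

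* If $\rho=3$, then $a$ has 15 parameters. By the Koszul complex, $\xi$ lies in a vector space of dimension $3+2\cdot8+6=25$. This gives the irreducible set of dimension 40.
* If $\rho=2$, then $a$ has 12 parameters and $\xi$ has $3\cdot3+3\cdot6=27$. The total is 39.
* If $\rho=1$, then $a$ has 7 parameters and $L\in\Lambda\otimes B_2$, where $\Lambda=\{\xi\in\Lambda^2\mathsf S^\vee:\xi(e_1,\cdot)=0\}$ has dimension 6.

In the last case (3.2) says that $\sum\operatorname{adj}L_m$ is scalar modulo $x_1$. We claim that these equations include a nondegenerate quadric on $\Lambda$. Failure is a closed $SO_3$-invariant condition on $[e_1]\in\mathbb P(\mathsf S)$, so it is enough to test a highest weight vector.

In a hyperbolic basis indexed by $+,0,-$, the space $\Lambda$ is then given by
$$L_{+++}=L_{++0}=L_{+0-}=0,\qquad L_{+00}=L_{++-}.$$
One of the equations is
$$L_{+00}L_{---}+L_{00-}L_{+--}+L_{000}L_{0--}-L_{00-}^2=0,$$
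which is nondegenerate. This proves the claim.

The solutions of $\sum_1^3 u_iv_i=0$ in binary quadrics have dimension at most 13. Indeed, if $\gcd(u_i)$ has degree $j$, there are $9-2j$ parameters for $u$ and $4+j$ for $v$; the case $u=0$ gives 9. So the total for $\rho=1$ is at most $7+13+18=38$. ∎

**Proposition 3.2.** *The non-even surfaces with $\deg\varphi=4$ have at most 30 moduli.*

*Proof.* Let $R_\Sigma$ be the coordinate ring of the quadric. Duality gives $\lambda:R\to R_\Sigma$ of degree $-3$. The trace gives $e\in R_3$ with $\lambda(e)=1$. The orthogonal complement of $\langle1,e\rangle$ is a self-dual maximal Cohen–Macaulay module with Hilbert series $4t^2/(1-t)^3$.

On a quadric of rank 3 or 4, every maximal Cohen–Macaulay module is a sum of shifted free modules and ideals of lines [Kn]. So the complement corresponds to $\mathcal O(-1,-2)\oplus\mathcal O(-2,-1)$ on $\mathbb P^1\times\mathbb P^1$, or to $\mathcal O(-3)^2$ on $\mathbb P(1,1,2)$.

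Over the Cox ring of $\Sigma$, choose generators $z_1,z_2$ with $\lambda(z_i^2)=0$ and $\lambda(z_1z_2)=1$. Then $1,z_1,z_2,z_1z_2$ is a basis. After completing squares, the relations are
$$z_1^2=a_1z_2+b_1,\qquad z_2^2=a_2z_1+b_2 .$$
On the smooth quadric this gives $2(4+15)-2-6=30$ moduli. On the cone, the canonical model is a $(6,6)$ complete intersection in $\mathbb P(1,1,2,3,3)$, and such surfaces are even [CLP, §3]. ∎

## 4. Triple covers

**Proposition 4.1.** *The non-even surfaces with $\deg\varphi=3$ form an irreducible family of dimension 35.*

We denote its closure by $\mathcal T$.

*Proof.* If $\Sigma$ is smooth, then $Z\ne0$. Otherwise a ruling would give a pencil $L$ on $\tilde S$ with $L^2=0$ and $K_{\tilde S}L=3+2EL$ odd.

If $\Sigma$ is a cone, the rulings give a pencil $|L|$ on $S$ without fixed part, with $K-2L$ effective. Its general member is irreducible because $q=0$ and $p_g=4$. We have $KL\in\{3,4\}$, and the index theorem leaves
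$$(KL,L^2)=(3,1),\ (4,2),\ (4,0).$$
In the second case $K=2L$. In the third, $\deg\varphi=3$ forces $Z\ne0$.

**Step 1: the smooth quadric and the case $(4,0)$ do not occur.** In these cases $\varphi$ lifts to a morphism to $\mathbb F_0$ or $\mathbb F_2$. Let $h$ be the hyperplane class and $\pi$ the finite part of the Stein factorization. Write $\pi_*\mathcal O=\mathcal O\oplus\mathcal F^\vee$. Hurwitz's formula gives $\det\mathcal F=5h$.

Outside finitely many points, the cover is a relative cubic in $\mathbb P(\mathcal F)$ with relative canonical sheaf $\mathcal O(1)$. It is defined by a section of $\operatorname{Sym}^3\mathcal F(-5h)$ [Mi].

The divisor $Z$ gives a section of $\pi_*\omega(-h)=\mathcal O(-3h)\oplus\mathcal F(-3h)$. Hence there is an exact sequence
$$0\to\mathcal O(3h+\Delta)\to\mathcal F\to\mathcal I(2h-\Delta)\to0,$$
with $\Delta\ge0$ and $\mathcal I$ of finite colength. The cubic is irreducible, so its image in $H^0(\mathcal I^3(h-3\Delta))$ is nonzero. This forces $\Delta=0$.

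Bicanonical forms give sections of $\operatorname{Sym}^2\mathcal F(-4h)$. Thus
$$13\le 9+h^0(\mathcal I(h))+h^0(\mathcal I^2),$$
so $\mathcal I=\mathcal O$, and the sequence splits. Then $S$ is birational to $a_1z^3+a_2z^2+a_3z+a_4=0$ over the quadric, with $\deg a_i=i$. This contradicts Lemma 2.2.

**Step 2: the case $(3,1)$.** The general $L$ has genus 3 and a free $g^1_3$, so it is not hyperelliptic. For such a pencil and our invariants, $|3L|$ and $|4L|$ are free [MP, §3].

The Weierstrass semigroup of $L$ at the base point $p$ is therefore $\langle3,4\rangle$, and $\bigoplus H^0(S,nL)$ surjects onto $\bigoplus H^0(L,np)$. It follows that $S$ is the minimal resolution of a normal hypersurface
$$Y=\{f_{12}(x_0,x_1,y,z)=0\}\subset\mathbb P(1,1,3,4),$$
where $f$ contains $y^4$ and $z^3$.

Since $K_Y^2=9$ and $\chi(\mathcal O_Y)=6$, the surface $Y$ has one elliptic point of degree one, and otherwise only rational double points. We may take this point to be the origin of the chart $x_1=1$, with coordinates $t=x_0,y,z$.

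Conversely, any such $Y$ gives a surface of $\mathcal M$ with $\deg\varphi=3$. Its canonical system is $\langle x_0^3,x_0^2x_1,x_0x_1^2,y\rangle$. An example is
$$f=(y^2-x_0x_1^5)^2+z^3+x_0^3x_1^9+x_0^{12}.\tag{4.1}$$
Its only singular point is the origin, where the leading form is $w^2+z^3+y^6$ with $w=y^2-t$.

We claim that an elliptic ideal containing such an $f$ imposes 16 conditions on forms of weighted degree 12. If $\alpha\ne0$, this follows from Lemma 2.3 with $V$ a hyperplane.

If $\alpha=0$, then $f$ vanishes to order at least 6 along the axis. On every line in $t=0$, however, $f$ has degree 3 or 4. So the axis is not in $t=0$, and we may take $u=t$. Then $u^4,u^3v,u^5$ also have weighted degree at most 12, which proves the claim.

There are 61 monomials of degree 12. The pairs $(\mathfrak a,f)$ therefore form an open subset of a rank 45 vector bundle over an irreducible 7-dimensional base. Their weighted blow-ups form a flat family with rational double points. Finally, $S$ determines $Y$, and the graded coordinate changes form a group of dimension 17. So there are $52-17=35$ moduli. ∎

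## 5. Septics

**Proposition 5.1.** *The surfaces in case (b) have at most 33 moduli.*

Here $\Gamma$ has degree 6 and $Q$ is a quadric. Let $\Pi$ be a general plane, $\Delta=\Gamma\cap\Pi$, $C\in|H|$ the corresponding curve, and $p=C\cap E$.

The curve $C$ is not hyperelliptic, $K_C=2H+2p$, and $h^0(C,H)=3$. Adjoint conics and cubics cut out $|2p|$ and $|H+2p|$. Hence
$$h^0(I_\Delta(2))=1,\qquad h^0(I_\Delta(3))=4,\qquad h^0(I(3))\in\{4,5\}.$$
By the Leray sequence, the singularities of the normalization of $\Sigma$ have total geometric genus $h^0(I(3))-4$.

### 5.1. The case $h^0(I(3))=4$

Every cubic in $I$ is divisible by $Q$. The normalization has rational singularities, so $h^0(I(5))=h^0(K_{\tilde S}+2H)=28$.

Let $G\in I_\Delta$ be a cubic not divisible by $Q_\Pi$. Suppose that they have a common factor. Then $Q=lm$ is reducible, and we may assume that $l_\Pi$ divides $G$. The ideal $I:l$ defines a curve of degree at most 2 in the plane $m=0$. It contains a quadric $n$ not divisible by $m$. Then $ln\in I$, a contradiction.

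Thus $I_\Delta=(Q_\Pi,G)$. Let $f$ be the equation of $\Sigma$. By (2.1), $f_\Pi$ has only double points, and
$$f_\Pi=a_1G^2+a_2GQ_\Pi+a_3Q_\Pi^2 .$$
The pullback of $Q$ to $C$ is the conductor divisor plus $2p$. So $a_1\cdot Q_\Pi=2\varphi(p)$ and $\Sigma\cdot Q=2\Gamma+2\ell$ as cycles, where $\ell$ is the line $\varphi(E)$.

The quadric $Q$ is not smooth, since the class $(7,7)$ is not divisible by 2. It is not an irreducible cone, since $\Gamma$ would then be cut out by a cubic.

So in suitable coordinates $x,y,r,s$ we have $\ell=\{x=y=0\}$ and $Q=xy$ or $x^2$. Moreover $\ell\not\subset\Gamma$, for otherwise $f_\Pi$ would have a triple point at $\varphi(p)$. A bar will denote restriction to $\ell$.

**Suppose $Q=xy$.** Then $I=(x,g_1)\cap(y,g_2)$ for cubics $g_1(y,r,s)$ and $g_2(x,r,s)$, and
$$f=yg_1^2+xg_2^2+xyf_5\in(x,g_1)^2\cap(y,g_2)^2 .$$
Hence there are cubics $h_1,h_2$ with
$$\bar g_2^2+yf_5|_{x=0}=g_1h_1,\qquad \bar g_1^2+xf_5|_{y=0}=g_2h_2 .$$
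So $\bar g_1$ and $\bar g_2$ have the same roots. They are not proportional, since $g_1,g_2$ would then glue to a cubic in $I$. Up to constants,
$$\bar g_1=s^2r,\quad \bar g_2=sr^2,\quad \bar h_1=r^3,\quad \bar h_2=s^3 .$$

On $\ell$ we have $\partial_y(g_1h_1)=\bar f_5=\partial_x(g_2h_2)$. This forces $\partial_yg_1$ to vanish at the point $s=0$ of $\ell$, and $\partial_xg_2$ to vanish at $r=0$.

There are 8 parameters for the two planes and two points, and 6 for each $g_i$. The quintic $f_5$ is determined modulo $H^0(I(5))$. This gives at most $8+12+28-1-15=32$ moduli.

**Suppose $Q=x^2$.** Then $f|_{x=0}=yg^2$ with $y\nmid g$. At the generic points of $\Gamma$ we have $I=(x^2,g+xh)$ for a local function $h$, and $f\in I^2$. Hence
$$f=yg^2+xgk+x^2f_5,$$
where $k(y,r,s)$ is a cubic with $k\equiv2yh \bmod g$.

So generically $I=(x^2,\gamma)$ with $\gamma=2yg+xk$. From $4yf=\gamma^2+x^2(4yf_5-k^2)$ we get $4yf_5-k^2\in I$. Its terms of order 0 and 1 in $x$ give a cubic $m$ with
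$$4yf_5|_{x=0}-k^2=gm,\qquad mk\in(g,y^2).$$
Thus $\bar g\bar m=-\bar k^2$ and $\bar g\mid\bar m\bar k$, whence $\bar g^2\mid\bar k^3$.

On the other hand $\bar g\nmid\bar k$. Indeed, $k=cg+2yh_2$ would put the cubic $g+xh_2$ in $I$. It follows that $\bar g$ is a cube $s^3$ and that $s^2\mid\bar k$. These are four conditions on $(g,k)$.

The plane and the line have 5 parameters, and $f_5$ is again determined modulo $H^0(I(5))$. This gives at most $5+20-4+28-1-15=33$ moduli.

### 5.2. The case $h^0(I(3))=5$

The extra cubic gives a 2-form $\eta$ on $\tilde S$ whose polar divisor $A\ne0$ is contracted by $H$. We have $h^1(\mathcal O_A)\le1$, so $\chi(\mathcal O_A)\ge0$. The form $\eta$ gives an injection $\mathcal O_A\to\omega_A$, so $\chi(\mathcal O_A)\le0$. Hence this injection is an isomorphism and $h^0(\mathcal O_A)=1$.

Put $m=EA$, so that $A^2=-2m<0$. The image $A_S\subset S$ has $KA_S=m$ and $A_S^2=m^2-2m$. The index theorem gives $m\le2$.

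Since $\Sigma$ is not covered by lines or conics, $h^0(A_S)=1$. Riemann–Roch and $q=0$ then give $h^0(K|_{A_S})=(3m-m^2)/2=1$. So the base scheme of $|K|$ contains a scheme of length $m$, and $m=1$.

Therefore $N=K_{\tilde S}+A$ is free, with $N^2=9$ and $h^0(N)=5$. It maps $S$ birationally onto a surface $Y\subset\mathbb P^4$ of degree 9. The normalization $Y^\nu$ has $\omega=\mathcal O(1)$ and an elliptic point of degree one.

This elliptic point is the only point over its image $P\in Y$, and $\varphi$ is the projection from $P$. Two general linear forms through $P$ cut out a scheme of length $9-7=2$ at the elliptic point.

**Suppose that $Y$ lies on no quadric.** We have $h^0(3N)\le h^0(K_{\tilde S}+2N)+1=33$. So $Y$ is a complete intersection of two cubics $f_1,f_2$. By adjunction it is normal. We may assume that $V=\{f_1=0\}$ is smooth at $P$.

The pairs $(f_1,\mathfrak a)$ have $35+7=42$ parameters. The exceptional pairs of Lemma 2.3 have codimension 3. So $(f_1,f_2)$ has at most $\max(42+19,\,39+22)=61$ parameters. This gives at most $61-4-24=33$ moduli.

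**Suppose that $Y$ lies on a quadric $W$.** It has rank 3 or 4, because $\deg Y$ is odd. It is smooth at $P$, because $\Sigma$ is not a quadric.

Some ruling of $W$ by planes cuts a pencil $|F|$ of curves of degree at most 4. The degree is exactly 4, since $S$ is of general type. We have $A_SF=0$ and $KF=4$. Also $F^2=0$, since $F^2=2$ would give $K\equiv2F$, contradicting $KA_S=1$.

So $S$ maps to the scroll $\mathbb F$ resolving $W$, and $\dim\operatorname{Aut}\mathbb F\ge11$. Replace $Y$ by the image of $S$ in $\mathbb F$. Then $Y=\{f=0\}\in|4H+F|$ and $K_Y=H+F$, where $H$ now denotes the hyperplane class of $\mathbb P^4$.

The conductor is therefore $t\mathcal O_{Y^\nu}$ for a fibre $t=0$. In $\mathbb F$ it is the ideal $(t,g)$ of a conic, and we lift $g$ to $H^0(2H)$. Thus $\mathcal O_{Y^\nu}=\mathcal O_Y+\mathcal O_Y\,g/t$ and $f\in(t,g)^2$.

Fix $t$ and the conic, which have 6 parameters. The equations with $f|_{t=0}=g^2$ form an affine space of dimension $6+h^0(4H-F)=46$.

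Choose $s\in H^0(H-F)$ nonzero at $P$, and put $w=g/(ts)$. Locally $Y^\nu$ is the hypersurface $f/t^2=0$ in the threefold $V=\{g=tsw\}$. Its equation can be varied by all cubics and by $w$ times all quadrics. There are two possibilities.

*(i) $t(P)\ne0$.* Locally $V=W$. By Lemma 2.3, the 7-dimensional family of elliptic ideals imposes 16 conditions. The exceptions form a subfamily of codimension 2, which imposes at least 13. So $f$ has at most $5+46-13=38$ parameters.

*(ii) $t(P)=0$.* Centre $w$ at the elliptic point. The fibre of $Y^\nu$ over $P$ is $\operatorname{Spec}\mathbb C[w]/(w^2)$. By comparing lengths, it is cut out by two general linear forms $u,v$ through $P$.

Complete $u,v$ to coordinates $u,v,x$ on $\mathbb F$. Modulo $(u,v)$, the two equations of $Y^\nu$ minimally generate $(x,w^2)$. If $V$ were singular, its equation would lie in $(x^2,xw)$, which is impossible. So $V$ is smooth with coordinates $u,v,w$. After a linear change, $u$ and $v$ have weights 1 and 2.

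The variations $w,uw,vw,u^2w$ and the cubics in $u,v$ give 13 conditions. Apply the proof of Lemma 2.3 to the tangent hyperplane of $W$. It gives 16 conditions unless the image of the axis is isotropic for the second fundamental form of $W$.

The ideals over $t=0$ have 6 parameters. If the conic is reduced, isotropy is a nontrivial condition on them. Indeed, over a smooth point of the conic, the images of the tangent spaces of $V$ form a pencil of planes as $w$ varies, and the second fundamental form is nonzero. So $f$ again has at most 38 parameters. If the conic is a double line, $f$ has at most 39 parameters, but the conic has three fewer.

In all cases there are at most $6+38-11=33$ moduli. This proves Proposition 5.1. ∎

## 6. Sextics and the component $\mathcal D$

**Proposition 6.1.** *The surfaces in case (c) with $\varphi$ birational form an irreducible 34-dimensional family, together with possibly some families of smaller dimension.*

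We denote the closure of the 34-dimensional family by $\mathcal D$.

*Proof.* **Step 1: a relative quartic.** The conductor curve is a line $\ell$. The planes through $\ell$ cut a pencil $|F|$ of quartics. These have genus at most 3 and $KF\ge4$. So the pencil is free of genus 3, and $EF=0$.

Let $\mathbb F=\operatorname{Bl}_\ell\mathbb P^3$, and let $\psi:\tilde S\to Y=\{f=0\}\in|4H+2F|$ be the induced morphism. The general $H$-sections and $F$-sections of $Y$ have arithmetic genera 9 and 3, so they are smooth. Hence $Y$ is normal, with $K_Y=H+F$ and $\chi(\mathcal O_Y)=8$. The map $\psi$ is its minimal resolution.

Write $K_{\tilde S}=\psi^*K_Y-D$. The adjoint plane $Q$ is a fibre $t=0$, and $\operatorname{div}(t)=D+2E$. Therefore
$$f=(l_1l_2)^2+tf_1+t^2f_2,$$
where $l_1,l_2$ are lines in that fibre. By normality, each $f_1|_{l_i}$ is a nonzero binary quartic.

The adjoint ideal $J=\psi_*\mathcal O(-D)$ contains $t$ and has colength $8-5=3$. It defines a scheme $\Xi$ in the plane $t=0$. Since $p_g=4$, this scheme is not collinear.

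Let $q$ run through a basis of the conics containing $\Xi$, lifted to quadrics. The three forms $q/t$ are holomorphic bicanonical forms. With the ten quadrics they form a basis of $H^0(2K)$. As $|2K|$ is free, a general $q$ generates $\mathcal O(-D)$ along $E$.

Hence $t$ and $q$ generate $\mathcal O(-D)$ near the whole fibre. So $(t,q)$ is a reduction of $J$, and $q$ meets the $l_i$ only at points of $\Xi$. The multiplicities $e_P$ of $J$ on $Y$ satisfy
$$e_P=2(q\cdot l_1l_2)_P,\qquad\sum_{P\in\Xi}e_P=8 .$$

**Step 2: weighted blow-ups.** At $P\in\Xi$, the ideal $J$ lifted to $\mathbb F$ has one of two forms:

* $(t,s',s^k)$, where we assign weights $(k,k,1)$;
* $(t,u^2,uv,v^2)$, where we assign weights $(2,1,1)$ to $t,u,v$ and put $k=2$.

Let $\mu$ be the weighted order of $f$, and let $n$ be the sum of the weights minus 1. Intersecting with two general elements of $J$ gives $e_P=\mu$ in the first case and $e_P=2\mu$ in the second.

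The surface $\tilde S$ dominates the weighted blow-up $Y^+$ of $Y$. Work in a smooth orbifold chart of the ambient blow-up, with exceptional divisor $\rho=0$. For general $j\in J$, the form $j\operatorname{Res}_Y$ is generically a unit times $\rho^{k+n-\mu}\operatorname{Res}_{Y^+}$. On $\tilde S$ it has neither zeros nor poles along $\psi$-exceptional curves. We conclude:

> **(∗)** We have $\mu\le k+n$. If $\mu=k+n-1$, then along each exceptional curve where the chart is étale, $\rho$ generates the conductor in the normalization of $Y^+$. In particular $Y^+$ is singular along that curve.

We write $f_{[m]}$ for the part of $f$ of weight $m$.

**Step 3: $\Xi$ is not curvilinear.** Otherwise each $e_P$ is even and at most $3k$. Only two possibilities remain.

*Two points $P,P'$ with $(k,e)=(2,6)$ and $(1,2)$.* The point $P'$ lies on exactly one of the lines, say $l_2$. This line also passes through $P$, transversally to $\Xi$. Since $f_1$ has weight at least 4 at $P$, the quartic $f_1|_{l_2}$ vanishes at least twice at $P$. So it vanishes at most twice at $P'$.

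Completing the square at $P'$ gives an equation $z^2=t\,b(t,s)$ with $\operatorname{ord}b(0,s)\le2$. This is a rational double point, contradicting $P'\in\Xi$.

*One point with $(k,e)=(3,8)$.* Then $l_1=l_2=l$ is tangent to $\Xi$. Take affine coordinates $l,s$ with $s'=l-s^2$. Let $\beta$ and $\gamma$ be the coefficients of $s's^2$ and $s'^2$ in $f_1$. Since $f_1$ has weight at least 5, we get $f_1|_l=(\gamma-\beta)s^4$. Hence $\gamma\ne\beta$. Also
$$f_{[8]}=s^2\,(s^6+\alpha ts^3+\beta ts'+\delta t^2).$$

The second factor is a conic in $(t,s',s^3)$. By (∗), $Y^+$ is singular along each of its components other than $s=0$. If the conic is $s^6$, the surface in the chart is also singular along $s=0$. Otherwise $\rho$ would vanish there to order 8, whereas ramification accounts only for a zero of order 2.

So the conic is a double line, and $f_{[9]}$ vanishes on that line. The first fact gives $\beta=0$. The coefficient of $s'^2$ in $f_{[9]}$ is $\gamma t$, so the second gives $\gamma=0$. This is a contradiction.

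**Step 4: the normal form.** Now $J=(t,u^2,uv,v^2)$ and $\mu=4$. Both lines pass through $P$, so $q_0=l_1l_2$ is a quadratic form in $u,v$.

By (∗), every factor of $f_{[4]}$ is multiple. Hence $f_{[4]}=(q_0+ct)^2$. Moreover $f_{[5]}$ vanishes on $q_0+ct=0$.

In fact $q_0+ct$ divides $f_{[5]}$. This needs an argument only when $q_0+ct=u^2$. If $u^2\nmid f_{[5]}$ in that case, $Y^+$ would be transversally nodal. Its conductor would have colength 2 in the normalization, whereas $\rho$ has colength 4. Therefore
$$f=g^2-h,\qquad g\equiv q_0+t(c+\lambda)\bmod(t(u,v)^2,t^2),\qquad h\in\mathfrak b=(t(u,v)^4,\,t^2(u,v)^2,\,t^3).\tag{6.1}$$
Here $\lambda(u,v)$ is linear. We may take $g\in H^0(2H+F)$, since $H^1(2H-F)=0$.

Since $H^1(4H-F)=0$, the form $h$ has $5+12+20=37$ parameters for every position of $P$ in the fibre. There are 5 parameters for the flag $\ell\subset Q$, 2 for $P$, and 6 for $(q_0,c,\lambda)$. So the sextics (6.1) form an irreducible family of dimension $5+2+6+37-1=49$.

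**Step 5: existence.** Take coordinates $t_0,t_1\in H^0(F)$, $e\in H^0(H-F)$ and $z,w\in H^0(H)$. In the chart $t_1=w=1$ put $(t,u,v)=(t_0,e,z)$. Set
$$g=t_0w^2+t_1(z^2-t_1^2e^2),\qquad h\in H^0(\mathfrak b(4H+2F))\text{ general and even in }w.\tag{6.2}$$
The allowed terms of $h$ include $t_0^6e^4$, $t_0^2z^4$, and $t_0t_1$ times any quartic in $t_1e,z$. By Bertini, $Y$ is smooth away from the two lines. The last terms make it smooth along the lines, except at $P$.

At $P$, use $r=g$ as a coordinate. With weights $(1,1,3)$ for $(u,v,r)$, the leading form is $r^2-h_6(u,v)$, with $h_6$ squarefree. By openness, the general member of (6.1) also has just one singular point, of this type.

The exceptional curve $G$ has genus 2 and $G^2=-2$. We have $D=2G$ and $J=(t,u^2,uv,v^2)$. Hence $p_g=4$, $\chi=5$ and $K_{\tilde S}^2=14-8=6$.

The fibre is $2(G+E_1+E_2)$, where the $E_i$ are the strict transforms of the lines. They are disjoint $(-1)$-curves. The canonical system is $|H|+2E_1+2E_2$. Contracting the $E_i$ gives a minimal surface in case (c), whose canonical image is the given sextic. So there are exactly $49-15=34$ moduli. ∎

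On $S$, the image of $G$ satisfies
$$G^2=0,\qquad KG=2,\qquad h^0(K-G)\ge3.\tag{6.3}$$
By specialization, every member of $\mathcal D$ has such an effective divisor.

## 7. Proofs of the theorems

### Proof of Theorem A

Apply §2.1 to the general member of a component. By [BP], [CLP], §2.2 and Propositions 3.1, 3.2, 4.1, 5.1 and 6.1, the component is one of the seven listed. Here $\mathcal C$ denotes the component of Proposition 3.1, which exists by [Ci].

It remains to see that $\mathcal T$ and $\mathcal D$ are components. Having a canonical involution is a closed condition, and so is having canonical image in a quadric.

The general member of $\mathcal T$ is not even and has no canonical involution. As $\dim\mathcal T=35$, it lies in none of the other six sets.

The general member of $\mathcal D$ has birational canonical map, so among the other six sets $\mathcal D$ could lie only in $\mathcal C$. Both have dimension 34, and their general members differ. ∎

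### Proof of Theorem B

We connect the components using double covers of nodal K3 surfaces, as in Todorov's construction [To].

**Lemma 7.1.** *If an involution of $S\in\mathcal M$ fixes a reduced canonical curve pointwise, then $S\in\mathcal C$.*

*Proof.* The 2-form defining this curve is invariant. It descends to a form without zeros on the smooth locus of the quotient. So the minimal resolution $T$ of the quotient is a K3 surface.

Let $N_1,\dots,N_k$ be its nodal curves and $B$ the rest of the branch divisor. Then $B^2=16$ and $B+\sum N_i=2\delta$. From $5=\chi(\mathcal O_S)=4+\delta^2/2$ we get $k=4$.

The class $B$ is primitive. Otherwise it would be divisible by 2, and $\frac12\sum N_i$ would be an effective class of square $-2$. This is impossible, since $\sum N_i$ is reduced and does not move.

Deform $T$ keeping $\delta$ and the $N_i$ algebraic. The curves $B$ and $N_i$ deform, and hence so does $S$. For a very general small deformation, these curves span $\operatorname{NS}(T)\otimes\mathbb Q$. Every divisor $D$ on the deformed surface $S'$ then pushes forward to an integer multiple of $B$. Therefore $K_{S'}D\in8\mathbb Z$.

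On the other hand, each of the other six components carries a divisor of canonical degree 2, 3 or 4:

* on $\mathcal G$, the genus 2 fibre, of degree 2;
* on $\mathcal D$, the divisor (6.3), of degree 2;
* on $\mathcal V$, the genus 2 curve over a sextuple point of the branch curve in [BP, §5], of degree 2;
* on $\mathcal T$, the curve $L$, of degree 3;
* on $\mathcal E_1$ and $\mathcal E_2$, the class $K/2$, of degree 4.

These classes persist under specialization. By Theorem A we get $S'\in\mathcal C$, and so $S\in\mathcal C$. ∎

The lemma applies to the surface (4.1) with $y\mapsto-y$, and to the surface (6.2) with $w\mapsto-w$. So $\mathcal T$ and $\mathcal D$ meet $\mathcal C$.

For $\mathcal G$, take a general elliptic K3 surface $y^2=x(x^2+a_4x+b_8)$, with fibre $F$ and zero section $\sigma$. Let $N_1,\dots,N_4$ be the identity components of four of its fibres of type $I_2$.

The class $B=4F+2\sigma+\sum N_i$ is nef, with $B^2=16$, $BN_i=0$ and $BF=2$. No elliptic pencil has $B$-degree 1, so $|B|$ is free and contains a smooth curve. We have $B+\sum N_i=2\delta$, where $\delta=2F+\sigma+\sum N_i$ has square 2 and a reduced connected member.

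Take the double cover branched along $B+\sum N_i$, and contract the four curves over the $N_i$. The result is minimal, with $K^2=8$, $p_g=4$, $q=0$ and a genus 2 pencil. Lemma 7.1 applies to it, so $\mathcal G$ meets $\mathcal C$.

The three sets in Theorem B are therefore connected. Surfaces in the first are simply connected, as in $\mathcal G$, and have odd intersection form, as in $\mathcal T$. Those in the second are simply connected with even intersection form. Those in the third have torsion. So the three homotopy types are distinct. ∎

### Proof of Theorem C

**The family $\mathcal M_0$.** It contains bidouble covers with free canonical system, and its members are not even [BP]. All members of $\mathcal D,\mathcal G,\mathcal T,\mathcal V$ have canonical base points. So the general member of $\mathcal M_0$ lies only on $\mathcal C$.

**The family $\mathcal M_2^{(0)}$.** By [BP, §4], its general member is the resolution of a double cover of a quintic del Pezzo surface with two singular points. The canonical map is obtained by projecting from these two general points onto a smooth cubic.

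The canonical image is not a quadric, which excludes every component except $\mathcal C$ and $\mathcal D$. The curves that are fixed in $|K|$ or contracted by $\varphi$ lie over the two points, so they span a negative definite lattice. Hence there is no divisor (6.3), and the surface lies only on $\mathcal C$.

**The family $\mathcal M_2^{(1)}$.** In the description of [BP, §4], blow up the five proper base points. The general member becomes the minimal model of a double cover of a general cubic surface $X$, branched along $l_1+l_2+B$. Here $l_1,l_2$ are lines meeting at $P$, and $F=l_1+l_2$. The curve $B\in|4H+F|$ has an ordinary quadruple point at $P$. The third line $\ell$ in the plane of $l_1,l_2$ does not contain $P$.

View $X$ as $\{g=0\}\in|2H+F|$ in $\operatorname{Bl}_\ell\mathbb P^3$. Lift the equation of $B$ to $h'\in H^0(4H+F)$. After subtracting $g$ times a quadric, $h'$ has weight at least 4 at $P$. Then $h=th'\in\mathfrak b$.

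The family $\{g=\varepsilon r,\ r^2=h\}$ has a single singular point, whose leading form $r^2-h_6(u,v)$ is independent of $\varepsilon$. So it has a simultaneous resolution. For $\varepsilon\ne0$ its equation is $g^2=\varepsilon^2h$, which has the form (6.1). Hence $\mathcal M_2^{(1)}\subset\mathcal D$.

It remains to show that $H^2(T_S)=0$, for then $S$ lies on only one component. Let $E$ be the exceptional curve of $\hat X=\operatorname{Bl}_PX$, and use $l_i,B$ also for the strict transforms. The dual of $H^2(T_S)$ is
$$H^0\big(\Omega^1_{\hat X}(\log(B+l_1+l_2))(K_{\hat X})\big)\ \oplus\ H^0\big(\Omega^1_{\hat X}(H+F-2E)\big).$$

In the first summand the residue along $B$ vanishes, since $K_{\hat X}$ is negative on every component of $B$. The class $-K_{\hat X}-l_1-l_2=\ell+E$ is effective. So this summand embeds in $H^0(\Omega^1_{\hat X})=0$.

The second summand embeds in $H^0(\Omega^1_X(H+F))=H^0(T_X(F))$. The conic bundle $|F|$ has five singular fibres, so the map from this space to $H^0(3F)$ is zero. The space is therefore spanned by $e\,dt$, where $e$ is the equation of $\ell$. This form vanishes only to first order along $E$, so the second summand is zero as well. ∎

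## References

* [BP] I. Bauer, R. Pignatelli, *Surfaces with $K^2=8$, $p_g=4$ and canonical involution*, Osaka J. Math. 46 (2009), 799–820.
* [CFM] C. Ciliberto, P. Francia, M. Mendes Lopes, *Remarks on the bicanonical map for surfaces of general type*, Math. Z. 224 (1997), 137–166.
* [Ci] C. Ciliberto, *Canonical surfaces with $p_g=p_a=4$ and $K^2=5,\dots,10$*, Duke Math. J. 48 (1981), 121–157.
* [CLP] F. Catanese, W. Liu, R. Pignatelli, *The moduli space of even surfaces of general type with $K^2=8$, $p_g=4$ and $q=0$*, J. Math. Pures Appl. 101 (2014), 925–948.
* [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.
* [Kn] H. Knörrer, *Cohen–Macaulay modules on hypersurface singularities I*, Invent. Math. 88 (1987), 153–164.
* [La] H. Laufer, *On minimally elliptic singularities*, Amer. J. Math. 99 (1977), 1257–1295.
* [Mi] R. Miranda, *Triple covers in algebraic geometry*, Amer. J. Math. 107 (1985), 1123–1158.
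* [MP] M. Mendes Lopes, R. Pardini, *Triple canonical surfaces of minimal degree*, Internat. J. Math. 11 (2000), 553–578.
* [Mu] M. Murakami, *Notes on hyperelliptic fibrations of genus 3, II*, arXiv:1303.5151.
* [Ol] P. Oliverio, *On even surfaces of general type with $K^2=8$, $p_g=4$, $q=0$*, Rend. Sem. Mat. Univ. Padova 113 (2005), 1–14.
* [Su] P. Supino, *On moduli of regular surfaces with $K^2=8$ and $p_g=4$*, Port. Math. 60 (2003), 353–358.
* [To] A. Todorov, *A construction of surfaces with $p_g=1$, $q=0$ and $2\le K^2\le8$*, Invent. Math. 63 (1981), 287–304.
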